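\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\one}{\mathbf{1}}
\newcommand{\mr}{\mathrm{r}}
\newcommand{\mv}{\mathrm{u}}
\newcommand{\mP}{\mathrm{P}}
\newcommand{\me}{\mathrm{e}}
\newcommand{\mq}{\mathrm{q}}
\newcommand{\ma}{\mathrm{a}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
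\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}

\title{Nonlinear Euler equations for a disordered\\ quantum anharmonic chain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the hydrodynamic limit, in the hyperbolic scaling, for a one-dimensional chain of quantum particles with random masses and nearest neighbor repulsion $g/r^2$. The case $g=0$ is the quantum hard-point gas. The masses are i.i.d.\ and bounded below, with finite mean and unbounded support. For almost every realization, the Schr\"odinger dynamics preserves local equilibrium, and the elongation, momentum and energy follow the full nonlinear Euler system as long as its solution is smooth. The density, the temperature, the interaction and Planck's constant are kept fixed. We use no noise, no ergodic hypothesis and no cutoff on large momenta. Two mechanisms replace ergodicity. The first is that a particle of mass $M$ transmits von Neumann entropy at a rate $O(M^{-1/5})$, in any state of bounded energy per particle. Hence no entropy is transported along the chain on the Euler scale. The second is scale invariance, which expresses the momentum current through the energy.
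\end{abstract}

\section{Introduction}\label{sec:intro}

A hydrodynamic limit describes the large scale motion of the conserved quantities of a many-body system by a closed partial differential equation. For a Hamiltonian system, with space and time rescaled by the same factor, the expected equation is the compressible Euler system. Its derivation is a problem that goes back to Morrey \cite{Mo}. One has to express the currents in terms of the conserved fields, and the usual way to do so rests on an ergodic property which is out of reach for deterministic dynamics. Olla, Varadhan and Yau \cite{OVY} obtained the Euler equations after adding a noise that supplies this property; see \cite{EO} for anharmonic chains. Without noise, the Euler equations have been derived in a limit of vanishing density \cite{DHM}. At fixed density there are results for integrable systems such as identical hard rods \cite{BDS}, but there the limit involves infinitely many conserved fields. The recent survey \cite{PS} describes the state of the problem.

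For quantum systems, Nachtergaele and Yau \cite{NY} derived the Euler equations for fermions under several conjectures, among them an ergodic hypothesis and a cutoff on large momenta. A linearized Euler equation for spin chains, with an unspecified set of conserved quantities, is proved in \cite{Do}. Euler equations also arise in limits where the interaction and Planck's constant are scaled with the number of particles \cite{CSWZ,CSZ}.

Our starting point is the work of Hannani \cite{Ha} on the quantum harmonic chain with random masses, which follows the classical result of Bernardin, Huveneers and Olla \cite{BHO} and was strengthened by Hannani and Huveneers \cite{HH}. These papers show that disorder can take the place of ergodicity, because Anderson localization freezes the thermal energy. Their dynamics is linear: elongation and momentum solve the wave equation, and the temperature has no effect on the motion. Whether anything similar can be done for an anharmonic interaction is left open in \cite{HH}.

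In this paper we treat the anharmonic chain
\begin{equation}\label{ham}
H_n=\sum_{x=1}^n\Big(\frac{p_x^2}{2m_x}+\frac{g}{(q_x-q_{x-1})^2}\Big)+P_*q_n,\qquad 0=q_0<q_1<\dots<q_n .
\end{equation}
Here $g\ge0$, $\hbar=1$, there is a wall at the origin, and a constant pressure $P_*>0$ acts on the last particle. For $g=0$ this is the quantum version of the hard-point gas with unequal masses, a standard model for numerical tests of one-dimensional hydrodynamics (see e.g.\ \cite{MS}). The masses are i.i.d.\ with mean $\bar m$, and their law does not depend on $n$. We assume that its support is unbounded, but the tail may be as thin as one likes.

Our main result, Theorem \ref{thm:main}, is that a chain prepared in a locally Gibbs state follows the Euler equations in Lagrangian coordinates,
\begin{equation}\label{euler}
\partial_t\mr=\partial_y\mv,\qquad \bar m\,\partial_t\mv=-\partial_y\mP,\qquad \partial_t\me=-\partial_y(\mP\mv),\qquad \me=\tfrac12\bar m\mv^2+\tfrac12\mP\mr ,
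\end{equation}
as long as the solution is smooth. The fields $\mr,\mv,\me,\mP$ are the elongation, velocity, energy and pressure. This is the complete, non-isentropic system of gas dynamics with adiabatic exponent $3$. To our knowledge, it is the first unconditional derivation of the full nonlinear Euler system from a Hamiltonian dynamics, classical or quantum, at fixed density, fixed interaction and positive temperature.

The proof rests on two mechanisms. The first is that heavy particles insulate. We show in Proposition \ref{prop:flux} that the time averaged entropy current through a particle of mass $M$ is $O(M^{-1/5})$, whatever the state. The bound depends on the total energy per particle, and not on the energy near the heavy particle. This matters, because heavy particles are rare and the energy could concentrate around them. What cannot concentrate is the time averaged force, by conservation of momentum. So the velocity of a heavy particle changes slowly, and the uncertainty principle limits the information that such a trajectory can carry. It follows that every macroscopic part of the chain obeys the second law separately.

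The second mechanism is scale invariance. The interaction scales like the kinetic energy, so the momentum current in a comoving frame is twice the energy density in that frame. This holds in every state, and no relaxation to equilibrium is needed. We combine the two facts through a modulated energy. The cubic energy current never appears, and this is why we need no cutoff.

Several ideas are borrowed. That the second law makes smooth flows stable is due to Dafermos \cite{Da}. The version which combines a local entropy inequality with a global energy balance is used for the Euler system in \cite{BF}. The virial theorem identifies the pressure in \cite{OVY,NY}. Rare bottlenecks are known to slow down transport \cite{DHO} and the growth of entanglement \cite{NRH}, and a heavy particle is the adiabatic piston of \cite{CLS}. Entangling rates of bounded interactions are estimated in \cite{CLV,VMV}, and Step 3 of Section \ref{sec:flux} is a variant of the bound for product Hamiltonians. These estimates do not give smallness here, because the interaction is singular and is not weak. The new point is to compute the entropy after a noisy measurement of two momenta. The noise makes neighboring outcomes almost indistinguishable, as in differential privacy \cite{DMNS}.

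\begin{remark}
Some disorder is necessary. With equal masses and $g=0$ the bulk of the chain is a free Fermi gas, in which a temperature gradient produces a heat current on the Euler scale. On the other hand, a shift of the elongations extends our result at once to rods of length $\ell$, with $\mr-\ell$ in place of $\mr$ in the equation of state.
\end{remark}

\begin{remark}
We do not treat general potentials, bounded mass distributions, or times after the first shock. We also do not obtain the classical analogue of our theorem: the proof of Proposition \ref{prop:flux} uses $\hbar>0$.
\end{remark}

\section{Model Description and Results}\label{sec:model}

We use the following notation.
\begin{itemize}
\item The Hilbert space is $\cH_n=\bigotimes_{x=1}^nL^2(\R_+,dr_x)$, where $r_x=q_x-q_{x-1}$. Inner products $(\cdot,\cdot)$ are antilinear in the first argument.
\item $p_x=-i\partial_{q_x}$ and $s_x=-i\partial_{r_x}$. Thus $p_x=s_x-s_{x+1}$, with $s_{n+1}=0$.
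\item $e_x=p_x^2/2m_x+g/r_x^2$, $\;Q_x=q_x/n$, and $M_x=m_1+\dots+m_x$.
\item A state $\sigma$ is a density matrix. Its averages are $\av{\cdot}_\sigma$, its entropy is $S(\sigma)=-\Tr\sigma\log\sigma$, and $\sigma(t)=e^{-itH_n}\sigma e^{itH_n}$. The reduced state of the variables $r_x$, $a<x\le b$, is $\sigma_{(a,b]}$. Standard properties of $S$ can be found in \cite{OP}.
\end{itemize}

The operator $H_n$ is defined by its quadratic form $\fh$, with Dirichlet conditions, on the domain $\cQ_n=\{\psi\in H^1_0(\R_+^n):q_n^{1/2}\psi\in L^2\}$. For $\psi\in\cQ_n$, the inequalities of Hardy and Cauchy--Schwarz give
\begin{equation}\label{hardy}
\|\psi/r_x\|\le2\|s_x\psi\|,\qquad \|s_x\psi\|^2\le2M_n\,\fh(\psi,\psi).
\end{equation}
All our states have finite energy, hence finite entropy, and unbounded observables are understood as quadratic forms on $\cQ_n$. The masses $(m_x)_{x\ge1}$ are i.i.d., and we assume
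\begin{equation}\label{masses}
m_x\ge m_{\min}>0,\qquad \bar m=\mathbb{E}(m_x)<\infty,\qquad \mathbb{P}(m_x>M)>0\ \text{ for every }M .
\end{equation}

Given continuous functions $\beta>0$, $u$ and $P>0$ on $[0,1]$, write $\beta_x=\beta(x/n)$, and so on. The corresponding locally Gibbs state is
\begin{equation}\label{gibbs}
\rho^n_{\beta,u,P}=\frac{e^{-H^n_{\beta,u,P}}}{Z_n},\qquad H^n_{\beta,u,P}=\sum_{x=1}^n\beta_x\Big(\frac{(p_x-m_xu_x)^2}{2m_x}+\frac g{r_x^2}+P_xr_x\Big).
\end{equation}
The thermodynamics of the chain is described by a single function $\varphi$ on $(0,\infty)$, defined in \eqref{phi}, which depends on $g$ and on the law of the masses. It is convex and $C^1$, with $\varphi'<0$ and $\varphi'(0+)=-\infty$. In particular, the range of $-\varphi'$ is a half-line.

A \emph{profile} is a triple $(\mr,\mv,\mP)$ of continuous functions on $[0,1]$ with $\mr,\mP>0$. We associate with it the energy $\me$ as in \eqref{euler}, and
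\[
\mq(y)=\int_0^y\mr,\qquad \kappa=\mr\,(\mP/2)^{1/3}.
\]
The profile is \emph{admissible} if $\kappa$ takes values in the range of $-\varphi'$, which means that the temperature is positive. The thermodynamic entropy per particle is
\[
\cS(\kappa)=\min_{\theta>0}\big(\varphi(\theta)+\theta\kappa\big).
\]

\begin{definition}\label{def:le}
A sequence of states $\sigma^n$ is in \emph{local equilibrium} with the admissible profile $(\mr,\mv,\mP)$ if, for all $y\in[0,1]$ and $f\in C^0([0,1])$, as $n\to\infty$,
\begin{gather}
\big\langle|Q_{\lfloor ny\rfloor}-\mq(y)|\big\rangle_{\sigma^n}\to0,\label{le1}\\
\frac1n\sum_{x=1}^nf\big(\tfrac xn\big)\big(\av{r_x}_{\sigma^n},\av{p_x}_{\sigma^n},\av{e_x}_{\sigma^n}\big)\to\int_0^1f\cdot(\mr,\bar m\mv,\me)\,dy,\label{le2}\\
\frac1nS(\sigma^n)\to\int_0^1\cS(\kappa)\,dy.\label{le3}
\end{gather}
\end{definition}

Condition \eqref{le3} says that the entropy is as large as \eqref{le2} permits. The next statement is proved in Appendix \ref{app}.

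\begin{proposition}\label{prop:gibbs}
Almost surely, the following holds for all $\beta,u,P$ as above. With $\theta=3\beta(P/2)^{2/3}$, we have $\frac1n\log Z_n\to\int_0^1\varphi(\theta)\,dy$, and the states \eqref{gibbs} are in local equilibrium with the profile
\[
\mr=-\varphi'(\theta)\,(2/P)^{1/3},\qquad\mv=u,\qquad\mP=P .
\]
Moreover, every admissible profile has a sequence of states in local equilibrium with it.
\end{proposition}

At the macroscopic level, fix $T>0$ and consider a solution of \eqref{euler} such that
\begin{equation}\label{bc}
\mr,\mv,\mP\in C^3([0,T]\times[0,1]),\qquad \mr,\mP>0,\qquad \mv(t,0)=0,\qquad \mP(t,1)=P_* .
\end{equation}
Such a solution exists for some $T>0$ if the data are smooth and compatible with the boundary conditions. From \eqref{euler} we get $\partial_t(\mP\mr^3)=0$. Thus $\kappa=\kappa(y)$ does not depend on time, and admissibility is preserved.

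\begin{theorem}\label{maintheorem}\label{thm:main}
Let $g\ge0$ and $P_*>0$, and assume \eqref{masses}. For almost every realization of the masses the following holds. Let $(\mr,\mv,\mP)$ solve \eqref{euler} and \eqref{bc}, with an admissible initial profile, and let $\rho^n$ be in local equilibrium with that profile. Then, for every $t\in[0,T]$, the states $\rho^n(nt)$ are in local equilibrium with $(\mr,\mv,\mP)(t,\cdot)$. In particular, for every $f\in C^0([0,1])$,
\[
\frac1n\sum_{x=1}^nf\big(\tfrac xn\big)\big(\av{r_x},\av{p_x},\av{e_x}\big)_{\rho^n(nt)}\to\int_0^1f(y)\,(\mr,\bar m\mv,\me)(t,y)\,dy .
\]
If $\rho^n=\rho^n_{\beta,u,P}$, then in addition the relative entropy of $\rho^n(nt)$ with respect to $\rho^n_{\beta(t),\mv(t),\mP(t)}$ is $o(n)$, where $\beta(t)=\beta\,(P/\mP(t))^{2/3}$.
\end{theorem}

The main step is the following result. It holds for arbitrary states and at all macroscopic times, including after shocks.

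\begin{theorem}\label{thm:entropy}
Under the same assumptions on the chain, almost surely, for every sequence of states with $\av{H_n}_{\sigma^n}=O(n)$, every $y\in[0,1]$ and every $T>0$,
\[
\sup_{0\le t\le T}\frac1n\Big|S\big(\sigma^n(nt)_{(0,ny]}\big)-S\big(\sigma^n_{(0,ny]}\big)\Big|\to0 .
\]
\end{theorem}

The paper is organized as follows. Section \ref{sec:pb} bounds the entropy of a block, and the time that two neighbors spend close to each other. Section \ref{sec:flux} proves Theorem \ref{thm:entropy}. In Section \ref{sec:second} we turn it into a lower bound on the local energy, and in Section \ref{sec:energy} we prove Theorem \ref{thm:main}. Constants $C,c>0$ may change from line to line and never depend on $n\ge2$. Unless stated otherwise, they may depend on the realization of the masses, which we take to satisfy $M_n/n\to\bar m$.

\section{Preliminary Bounds}\label{sec:pb}

\subsection{Spectrum of a block}

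Let $B$ be a set of $N$ consecutive labels. Put the particles of $B$ between two walls at distance one, at positions $0=z_0<z_1<\dots<z_{N+1}=1$. Let $h_B$ be their Hamiltonian: the kinetic energy, with Dirichlet conditions, plus $\sum_{i=0}^Ng(z_{i+1}-z_i)^{-2}$. In a box of length $R$ the Hamiltonian is unitarily equivalent to $R^{-2}h_B$. Let $A_B(1)\le A_B(2)\le\dots$ be the eigenvalues of $h_B^{1/3}$, and define
\[
\varphi_B(\theta)=\max_{k\ge1}\big(\log k-\theta A_B(k)\big),\qquad\varphi_\emptyset=0 .
\]

\begin{lemma}\label{lem:spec}
If $B$ and $B'$ are adjacent, then $A_{B\cup B'}(kk')\le A_B(k)+A_{B'}(k')$. Moreover,
\begin{equation}\label{count}
\log k\le\frac{3N}2\log\frac{A_B(k)}N+\sum_{x\in B}\Big(2+\frac12\log m_x\Big).
\end{equation}
\end{lemma}

\begin{proof}
Write $A=A_B(k)$ and $A'=A_{B'}(k')$. Divide the unit box into two boxes of lengths $\ell=A/(A+A')$ and $\ell'=1-\ell$. The interaction between the two blocks is at most the wall potentials that it replaces. So products of eigenfunctions span a space of dimension $kk'$ on which the energy is at most $A^3/\ell^2+A'^3/\ell'^2=(A+A')^3$. The min-max principle gives the first claim. For the second, comparison with the free heat kernel gives
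\[
ke^{-\tau A^3}\le\Tr e^{-\tau h_B}\le\frac1{N!}\prod_{x\in B}\Big(\frac{m_x}{2\pi\tau}\Big)^{1/2},
\]
and we take $\tau=N/A^3$.
\end{proof}

Hence $\varphi_B$ is superadditive in $B$, and $-C\theta N\le\varphi_B(\theta)\le C_\theta N+\frac12\sum_{x\in B}\log m_x$. By Kingman's theorem \cite{Ki}, almost surely
\begin{equation}\label{phi}
\frac1N\varphi_{\{1,\dots,N\}}(\theta)\to\varphi(\theta):=\lim_N\frac1N\mathbb{E}\varphi_{\{1,\dots,N\}}(\theta)=\sup_N\frac1N\mathbb{E}\varphi_{\{1,\dots,N\}}(\theta).
\end{equation}
These functions are convex, so the convergence is locally uniform in $\theta$. By \eqref{count}, $A_{\{1,\dots,N\}}(1)\ge cN$, so $\varphi$ is strictly decreasing. Also $\varphi\ge\mathbb{E}\varphi_{\{1\}}$, which tends to infinity as $\theta\to0$. Differentiability is proved in Appendix \ref{app}. Finally, if $a_n/n\to y$ and $b_n/n\to y'$, superadditivity and \eqref{phi} give, locally uniformly in $\theta$,
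\begin{equation}\label{philocal}
\varphi_{\{a_n+1,\dots,b_n-1\}}(\theta)\le n(y'-y)\varphi(\theta)+o(n).
\end{equation}

\subsection{Entropy of a block}

For integers $0\le a<b\le n$, let $B=\{a+1,\dots,b-1\}$ and $R=q_b-q_a$. For $v\in\R$ put
\[
E^v=\sum_{a<x<b}\frac{(p_x-m_xv)^2}{2m_x}+\sum_{a<x\le b}\frac g{r_x^2},\qquad
\cA(\sigma)=\big(\min_v\av{E^v}_\sigma\big)^{1/3}\av R_\sigma^{2/3}.
\]
These quantities depend only on $\sigma_{(a,b]}$. By the arithmetic-geometric mean inequality, for all $\gamma,\varpi>0$,
\begin{equation}\label{amgm}
\gamma\av{E^v}_\sigma+\varpi\av R_\sigma\ge\Lambda(\gamma,\varpi)\,\cA(\sigma),\qquad\Lambda(\gamma,\varpi):=3\gamma^{1/3}(\varpi/2)^{2/3}.
\end{equation}
In particular $\cA(\sigma)\le C\av{H_n}_\sigma$.

\begin{lemma}\label{lem:block}
For $\theta$ in a compact subset of $(0,\infty)$, and for all $a$, $b$ and $\sigma$,
\[
S(\sigma_{(a,b]})\le\varphi_B(\theta)+\theta\cA(\sigma)+C\big(\log n+\av{H_n}_\sigma/n\big).
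\]
\end{lemma}

\begin{proof}
Take a minimizing $v$; it satisfies $|v|\le C\av{H_n}^{1/2}$. Conjugate the state by the unitary $\exp(-iv\sum_{x\in B}m_x(q_x-q_a))$. This acts inside the block, replaces $E^v$ by $E^0$, and shifts each $s_x$ by at most $|v|M_n$. Next use the variables $R$ and $z_i=(q_{a+i}-q_a)/R$, multiplying wave functions by $R^{N/2}$, where $N=|B|$. The space of the block becomes $L^2(dR)\otimes L^2(dz)$, and $E^0=R^{-2}\otimes h_B$. By subadditivity it suffices to bound the entropies of the two marginals.

H\"older's inequality for commuting operators gives $\av{h_B^{1/3}}\le\cA(\sigma)$. Compare the $z$ marginal with the state that gives the $k$th eigenvector of $h_B$ a weight proportional to $k^{-1-1/n}$. Since relative entropy is nonnegative and $\log k\le\varphi_B(\theta)+\theta A_B(k)$, the entropy of this marginal is at most
\[
(1+1/n)\big(\varphi_B(\theta)+\theta\cA(\sigma)\big)+\log(n+1).
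\]
In the original variables $\partial_R$ is $\sum_{a<x\le b}(r_x/R)\partial_{r_x}+N/2R$. By \eqref{hardy}, the number $\tau^{-1}:=1+\av{-\partial_R^2+R}$ is therefore at most a fixed power of $C(n+\av{H_n})$. Since $\Tr e^{-\tau(-\partial_R^2+R)}\le\tau^{-3/2}$, the entropy of the $R$ marginal is at most $1+\frac32\log\tau^{-1}$. Adding the two bounds proves the lemma.
\end{proof}

We will also condition on macroscopic positions. Let $\zeta_1,\dots,\zeta_I$ be real smooth functions of $Q_a$ and $Q_b$, with bounded derivatives and $\sum_\alpha\zeta_\alpha^2=1$. Set $w_\alpha=\av{\zeta_\alpha^2}_\sigma$ and $\sigma^\alpha=\zeta_\alpha\sigma\zeta_\alpha/w_\alpha$, omitting the $\alpha$ with $w_\alpha=0$. Then
\begin{equation}\label{cond}
\sum_\alpha w_\alpha\av{H_n}_{\sigma^\alpha}\le\av{H_n}_\sigma+Cn^{-2},\qquad S(\sigma)\le\sum_\alpha w_\alpha S(\sigma^\alpha)+\log I .
\end{equation}
The first inequality is the IMS localization formula, and it also holds for $H^n_{\beta,u,P}$. The second holds because a unital channel does not decrease entropy, and mixing $I$ states adds at most $\log I$. The second inequality remains true for the reduced states on $(a,b]$ if the partition is the product of a partition in $Q_a$ and a partition in $Q_b-Q_a$. Indeed, the first factor acts outside the block and the second acts inside it.

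\subsection{Virial estimates}

Let $X=\sum_xX_x\partial_{q_x}$ be a vector field on $\R^n$ with continuous bounded derivatives of orders $0$ to $3$. With $\Delta_m=\sum_zm_z^{-1}\partial_{q_z}^2$, define the forms
\[
G_X=\re\sum_xX_xp_x,\qquad T_X=\re\sum_{x,z}\frac1{m_z}\,p_z(\partial_{q_z}X_x)p_x-\frac14\Delta_m\operatorname{div}X .
\]
Let $\Omega=\{0<q_1<\dots<q_n\}$. To avoid any question of regularity at $\partial\Omega$ we use one-sided domain variations, as in \cite{Sa}.

\begin{lemma}\label{lem:virial}
Take averages in $\sigma(t)$.
\begin{enumerate}
\item[(i)] If $Xr_x\ge0$ on $\Omega$ for all $x$, then $\frac d{dt}\av{G_X}\ge\av{T_X-P_*X_n}$ in the sense of distributions.
\item[(ii)] If $|Xr_x|\le Cr_x$ on $\Omega$ for all $x$, then $\frac d{dt}\av{G_X}=\big\langle T_X+\sum_x2gr_x^{-3}Xr_x-P_*X_n\big\rangle$.
\end{enumerate}
\end{lemma}

\begin{proof}
By linearity and approximation in the form norm, it is enough to treat a vector $\psi$ in the domain of $H_n$. Extend it by zero outside $\Omega$, and let $\psi_\tau=e^{-i\tau G_X}\psi$ be its transport, as a half-density, by the flow of $X$. In case (i) the flow maps $\Omega$ into itself for $\tau\ge0$, so $\psi_\tau\in\cQ_n$. Since $\fh\ge0$,
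\[
\fh(\psi_\tau,\psi_\tau)-\fh(\psi,\psi)\ge2\re(H_n\psi,\psi_\tau-\psi)=-\tau\frac d{dt}\av{G_X}+o(\tau).
\]
A change of variables shows that the kinetic energy of $\psi_\tau$ has derivative $-\av{T_X}$ at $\tau=0$, and that the average of $q_n$ has derivative $\av{X_n}$. The repulsive energy does not increase with $\tau$. This proves (i). In case (ii) the flow preserves $\Omega$ for both signs of $\tau$, and the repulsive energy is differentiable by dominated convergence. So the inequality becomes an equality.
\end{proof}

For $2\le x\le n-1$, define the reduced mass and the relative derivative
\[
\frac1{\mu_x}=\frac1{m_{x-1}}+\frac1{m_x},\qquad D_x=\mu_x\Big(\frac{\partial_{q_x}}{m_x}-\frac{\partial_{q_{x-1}}}{m_{x-1}}\Big)=\partial_{r_x}-\frac{\mu_x}{m_{x-1}}\partial_{r_{x-1}}-\frac{\mu_x}{m_x}\partial_{r_{x+1}} .
\]
The next bound is an estimate of Morawetz type. It holds at each single bond, with no average over $x$.

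\begin{lemma}\label{lem:morawetz}
Let $\psi(t)=e^{-itH_n}\psi$ with $\psi\in\cQ_n$ and $\|\psi\|=1$. For all $\lambda,t>0$,
\[
\int_0^t\|\one_{r_x\le\lambda}D_x\psi(t')\|^2dt'\le C\mu_x\lambda\Big(t+\sqrt{M_n\av{H_n}}\Big),
\]
where $C$ depends only on $P_*$. The same bound holds for a purification of a mixed state.
\end{lemma}

\begin{proof}
Let $F(r)=r/(r+\lambda)$ for $r\ge0$, extended smoothly to $\R$, and take $X=F(r_x)D_x+\partial_{r_{x-1}}+\partial_{r_{x+1}}$. On $\Omega$ we have $Xr_z\ge0$ for all $z$, and $X_n=Xq_n=2$. Moreover,
\[
\av{T_X}=\frac1{\mu_x}\int\Big(F'|D_x\psi|^2-\frac14F'''|\psi|^2\Big),\qquad F'=\frac\lambda{(r_x+\lambda)^2},\quad F'''=\frac{6\lambda}{(r_x+\lambda)^4}.
\]
On each line of direction $D_x$, parametrized by $r_x$, the function $\psi$ vanishes for $r_x\le0$. An integration by parts and the Cauchy--Schwarz inequality give
\[
\int|\psi|^2(r_x+\lambda)^{-4}\le\frac49\int|D_x\psi|^2(r_x+\lambda)^{-2}.
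\]
Hence
\[
\av{T_X}\ge\frac1{3\mu_x}\int F'|D_x\psi|^2\ge\frac1{12\mu_x\lambda}\|\one_{r_x\le\lambda}D_x\psi\|^2 .
\]
By \eqref{hardy}, $|\av{G_X}|\le4\sqrt{2M_n\av{H_n}}$ at all times. Now integrate Lemma \ref{lem:virial}(i).
\end{proof}

Along the same lines, the one-dimensional inequalities of Poincar\'e and Hardy give
\begin{equation}\label{poincare}
\|\one_{r_x\le\lambda}\psi\|\le\lambda\|\one_{r_x\le\lambda}D_x\psi\|,\qquad\|\psi/r_x\|^2\le1+4\|\one_{r_x\le1}D_x\psi\|^2 .
\end{equation}

\section{Entropy Current through a Heavy Particle}\label{sec:flux}

\begin{proposition}\label{prop:flux}
Let $2\le a\le n-2$ and $m_a=M\ge1$. Suppose that $m_{a\pm1}\le C_0$, $M_n\le C_0n$ and $\av{H_n}_\sigma\le C_0n$. Then for all $t\ge0$,
\[
\big|S(\sigma(t)_{(0,a]})-S(\sigma_{(0,a]})\big|\le C\big(M^{-1/5}(n+t)+\log n\big),
\]
where $C$ depends only on $C_0$, $m_{\min}$, $g$ and $P_*$.
\end{proposition}

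\begin{proof}
Purify $\sigma$ to a unit vector $\psi\in\cH_L\otimes\cH_R$. Here $\cH_L$ carries $r_1,\dots,r_a$, and $\cH_R$ carries the other elongations and the purifying system. We write $L$ for the index $a$ and $R$ for the index $a+1$, as in $r_L,s_L,D_L,\mu_L$. The only term of $H_n$ that couples the two factors is $(s_L-s_R)^2/2M$. For any vector $\Phi$, let $\rho^L[\Phi]$ and $\rho^R[\Phi]$ be its two unnormalized reduced density matrices. They have the same nonzero eigenvalues. Let $\eta(\lambda)=-\lambda\log\lambda$, so that $S(\sigma_{(0,a]})=\Tr\eta(\rho^L[\psi])$.

\medskip\noindent\textit{Step 1. A modified entropy.}
Choose a real $\chi\in C_c^\infty((\frac12,2))$ such that $\chi_k(r)=\chi(2^{-k}r)$ satisfies $\sum_{k\in\Z}\chi_k^2=1$ on $(0,\infty)$. Define the isometry
\[
W_L:\cH_L\to\hat\cH_L=\ell^2(\Z)\otimes L^2(\R_+^{a-1}\times\R),\qquad W_L\psi=(\chi_k(r_L)\psi)_k .
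\]
In $\hat\cH_L$ the variable $r_L$ runs over the whole line, so $s_L$ is self-adjoint there. Define $W_R$ and $\hat\cH_R$ in the same way, and let $\Psi=W_LW_R\psi$. This vector has the same Schmidt coefficients as $\psi$.

Let $\nu(\xi)=(1+\frac23|\xi|)^{-4}$. This is a probability density with finite variance, and
\begin{equation}\label{nu}
\nu\le1,\qquad\nu(\xi)\le(1+|\xi-\xi'|)^4\,\nu(\xi').
\end{equation}
Fix a resolution $K\ge1$. For $b,c\in\R$ set
\[
N_b=\nu(s_L/K-b)^{1/2},\qquad N'_c=\nu(s_R/K-c)^{1/2},\qquad\Psi_{bc}=N_bN'_c\Psi .
\]
The map $\Psi\mapsto(\Psi_{bc})$ is an isometry into $L^2(db\,dc)$. We define
\[
\tilde S(\psi)=\iint\Tr\eta(\rho^L[\Psi_{bc}])\,db\,dc,
\]
and we claim that
\begin{equation}\label{compare}
0\le\tilde S(\psi)-S(\sigma_{(0,a]})\le C\log n .
\end{equation}
If $0\le\tau\le\rho$, then operator monotonicity of the logarithm and positivity of the relative entropy give
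\[
0\le\Tr\eta(\tau)+\Tr\tau\log\rho\le-\Tr\tau\cdot\log(\Tr\tau/\Tr\rho).
\]
Apply this to $\rho^R[N_b\Psi]\le\rho^R[\Psi]$ and integrate in $b$. Then apply it to $\rho^L[\Psi_{bc}]\le\rho^L[N_b\Psi]$ and integrate in $c$ and $b$. In both cases $\rho$ is the integral of $\tau$ over the new outcome. We find that the difference in \eqref{compare} lies between $0$ and the differential entropy of the probability density $\|\Psi_{bc}\|^2$. By \eqref{hardy} and the bound $\sum_k|\chi_k'(r)|^2\le Cr^{-2}$, this density has second moment at most $Cn^2$. This proves \eqref{compare}.

For $0<\epsilon<1$, let $\tilde S_\epsilon$ be defined like $\tilde S$, with $\eta(\lambda+\epsilon)-\eta(\epsilon)$ in place of $\eta(\lambda)$. The derivative of this function,
\[
f(\lambda)=-1-\log(\lambda+\epsilon),
\]
is bounded on $[0,1]$, so $\tilde S_\epsilon$ is continuous in norm. We will prove, with $C$ independent of $\epsilon$ and $K$, that
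\begin{equation}\label{goal}
|\tilde S_\epsilon(\psi(t))-\tilde S_\epsilon(\psi)|\le C(n+t)\big(K^2/M+K^{-1/2}\big).
\end{equation}
Since $\tilde S_\epsilon\uparrow\tilde S$ as $\epsilon\downarrow0$, the choice $K=M^{2/5}$ then gives the proposition. By a spectral truncation, it is enough to prove \eqref{goal} for $\psi$ in the domain of $H_n$.

\medskip\noindent\textit{Step 2. The time derivative.}
Set
\[
Z_{bc}=f(\rho^L[\Psi_{bc}])\Psi_{bc}=f(\rho^R[\Psi_{bc}])\Psi_{bc},\qquad Z=\iint N_bN'_cZ_{bc}\,db\,dc .
\]
Differentiating the traces, we obtain
\begin{equation}\label{deriv}
\frac d{dt}\tilde S_\epsilon(\psi(t))=2\im(Z,W_LW_RH_n\psi).
\end{equation}
We can write $Z=\Gamma(s_L)\Psi$. Here $\Gamma(s_L)$ is the Fourier multiplier in $r_L$ whose symbol is the bounded self-adjoint operator on $\hat\cH_R$ given by
\[
\Gamma(\xi)=\iint\nu(\xi/K-b)\,N'_c\,f(\rho^R[\Psi_{bc}])\,N'_c\,db\,dc .
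\]
By \eqref{nu}, $\rho^R[\Psi_{bc}]\le(1+|b-b'|)^4\rho^R[\Psi_{b'c}]$ for all $b,b'$. Operator monotonicity of the logarithm gives
\[
\|f(\rho^R[\Psi_{bc}])-f(\rho^R[\Psi_{b'c}])\|\le4\log(1+|b-b'|).
\]
After a shift of the variable $b$, this yields the key estimate
\begin{equation}\label{lip}
\|\Gamma(\xi)-\Gamma(\xi')\|\le4\log(1+|\xi-\xi'|/K).
\end{equation}

Let $U(r)=g/r^2+P_*r$, so that the potential in $H_n$ is $\sum_xU(r_x)$. Let $\fh_0$ be the form on $\hat\cH_L\otimes\hat\cH_R$ obtained from $\fh$ by deleting $U(r_L)$ and $U(r_R)$. Then
\[
\fh_0=h_L+h_R-s_Ls_R/M,
\]
where $h_L$ and $h_R$ act on one factor only, and dominate $s_L^2/2M$ and $s_R^2/2M$ respectively. All three terms commute with $N_b$ and $N'_c$. By \eqref{hardy}, $\Psi$ belongs to the form domains of $h_L$ and $h_R$. So do $Z_{bc}$ and $Z$, because the bounded operator in the definition of $Z_{bc}$ can be placed on either factor.

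Denote the components in $\ell^2(\Z)\otimes\ell^2(\Z)$ by indices $k,l$, and let $\vartheta=\chi_k(r_L)\chi_l(r_R)$. Then $\vartheta Z_{kl}$ is in the form domain of $H_n$, and an integration by parts gives
\[
(Z_{kl},\vartheta H_n\psi)=\fh_0(Z_{kl},\vartheta\psi)+\Big(Z_{kl},\ \big(U(r_L)+U(r_R)\big)\vartheta\psi+\sum_z\frac{\partial_{q_z}\vartheta\,\partial_{q_z}\psi}{m_z}+\frac12(\Delta_m\vartheta)\psi\Big).
\]
The function $\frac12\Delta_m\vartheta$ contains the mixed term $-M^{-1}\chi_k'(r_L)\chi_l'(r_R)$, and we assign half of it to each side. Summing over $k$ and $l$, we get
\begin{equation}\label{split}
(Z,W_LW_RH_n\psi)=\iint\fh_0(Z_{bc},\Psi_{bc})\,db\,dc+I_L+I_R .
\end{equation}
Here
\begin{equation}\label{IL}
I_L=\sum_k\big(\chi_k\phi,\ \Gamma(s_L)\,(\chi_k'\,\Xi+u_k\phi)\big),\qquad u_k=U\chi_k+\frac{\chi_k''}{2\mu_L},
\end{equation}
where the functions $\chi_k,\chi_k',u_k$ are evaluated at $r_L$, and
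\[
\phi=W_R\psi,\qquad\Xi=\frac1{\mu_L}W_RD_L\psi-\frac1{2M}\big(\chi_l'(r_R)\psi\big)_l .
\]
The term $I_R$ is the mirror image of $I_L$. The sums converge absolutely, since $\psi/r_L$, $r_L^{1/2}\psi$ and $\Xi$ are square integrable, and likewise on the right.

\medskip\noindent\textit{Step 3. The coupling term.}
Fix $b,c$ and take a Schmidt decomposition $\Psi_{bc}=\sum_i\sqrt{\lambda_i}\,v_i\otimes v_i'$. A Hermitian form $h$ on the left factor contributes $\sum_if(\lambda_i)\lambda_ih(v_i,v_i)$ to $\fh_0(Z_{bc},\Psi_{bc})$, and this is real. The same holds on the right. In the imaginary part we may therefore discard $h_L$ and $h_R$, and replace $s_Ls_R$ by $AB$, where $A=s_L-Kb$ and $B=s_R-Kc$. With $A_{ij}=(v_i,Av_j)$ and $B_{ij}=(v_i',Bv_j')$,
\[
\im(AZ_{bc},B\Psi_{bc})=\frac12\sum_{i,j}\big(f(\lambda_i)-f(\lambda_j)\big)\sqrt{\lambda_i\lambda_j}\,\im(A_{ij}B_{ij}).
\]
We have $\sqrt{\lambda_i\lambda_j}\,|f(\lambda_i)-f(\lambda_j)|\le\sqrt{\lambda_i\lambda_j}\,|\log(\lambda_i/\lambda_j)|\le\lambda_i+\lambda_j$. So the modulus of this expression is at most $\sum_{i,j}\lambda_j|A_{ij}||B_{ij}|\le\|A\Psi_{bc}\|\|B\Psi_{bc}\|$. Finally,
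\[
\iint\|A\Psi_{bc}\|^2db\,dc=\iint\|B\Psi_{bc}\|^2db\,dc=K^2\int\xi^2\nu(\xi)\,d\xi .
\]
We conclude that
\begin{equation}\label{coupling}
\Big|\im\iint\fh_0(Z_{bc},\Psi_{bc})\,db\,dc\Big|\le CK^2/M .
\end{equation}

\medskip\noindent\textit{Step 4. The collision terms.}
Write $\Gamma=\Gamma(s_L)$ and $\ell(\lambda)=\log(1+1/(K\lambda))$. By \eqref{lip}, $\|[e^{i\xi r_L},\Gamma]\|\le4\log(1+|\xi|/K)$. Use Fourier inversion and the inequality $\log(1+|\xi|x)\le(1+|\xi|)\log(1+x)$, valid for $x\ge0$. For each fixed $\zeta\in C_c^\infty(\R)$ this gives $\|[\zeta(r_L/\lambda),\Gamma]\|\le C_\zeta\,\ell(\lambda)$. Since $m_{\min}/2\le\mu_L\le C_0$, we get
\begin{equation}\label{comm}
\|[\chi_k,\Gamma]\|\le C\ell(2^k),\qquad\|[u_k,\Gamma]\|\le C(4^{-k}+2^k)\,\ell(2^k).
\end{equation}

We now show that only these commutators enter $\im I_L$. Let $\one_j$ be the indicator of $\{2^j\le r_L<2^{j+1}\}$. The function $\chi_k'\one_j$ vanishes unless $k\in\{j,j+1\}$, and $\sum_k\chi_k\chi_k'=0$. Therefore
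\[
\sum_k\chi_k\Gamma\chi_k'\one_j=\one_{0<r_L\le2^{j+2}}\sum_{k=j}^{j+1}[\chi_k,\Gamma]\,\chi_k'\one_j .
\]
Summed over $j$, this takes care of the terms with $\Xi$ in \eqref{IL}. For the other terms,
\[
2i\im(\chi_k\phi,\Gamma u_k\phi)=\big(\phi,(\chi_k\Gamma u_k-u_k\Gamma\chi_k)\phi\big).
\]
In this expression $\phi$ may be restricted to $\{2^{k-1}<r_L<2^{k+1}\}$ on both sides, and the operator equals $\chi_k[\Gamma,u_k]-u_k[\Gamma,\chi_k]$. Using \eqref{comm} and $\lambda\ell(\lambda)\le1/K$, we obtain
\begin{equation}\label{ILbound}
|\im I_L|\le\frac CK+C\sum_{\lambda\in2^{\Z}}\ell(\lambda)\Big(\frac{\|\one_{r_L\le4\lambda}\psi\|\,\|\one_{r_L\le2\lambda}\Xi\|}\lambda+\frac{\|\one_{r_L\le2\lambda}\psi\|^2}{\lambda^2}\Big).
\end{equation}

We have $\|\one_{r_L\le\lambda}\Xi\|\le C\|\one_{r_L\le\lambda}D_L\psi\|+C\|\psi/r_R\|$. Lemma \ref{lem:morawetz} and \eqref{poincare}, at the bonds $a$ and $a+1$, give
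\[
\int_0^t\|\one_{r_L\le\lambda}\psi\|^2\le C(n+t)\min(1,\lambda^3),\qquad\int_0^t\|\one_{r_L\le\lambda}\Xi\|^2\le C(n+t)(1+\lambda).
\]
So the time integral of the bracket in \eqref{ILbound} is at most $C(n+t)\lambda^{1/2}$, for every $\lambda$. Since $x^{1/2}\log(1+1/x)$ is summable along dyadic sequences,
\[
\int_0^t|\im I_L|\le\frac{Ct}K+C(n+t)\sum_{\lambda\in2^{\Z}}\lambda^{1/2}\ell(\lambda)\le C(n+t)K^{-1/2}.
\]
The same bound holds for $I_R$. Together with \eqref{deriv}, \eqref{split} and \eqref{coupling}, this proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:entropy}]
By \eqref{masses} and the ergodic theorem, almost surely, for every integer $M$ the set $\{a:m_a\ge M,\ m_{a\pm1}\le\bar m\}$ has a positive asymptotic density. Choose $a_n$ in this set with $2\le a_n\le n-2$ and $a_n/n\to y$. By the triangle inequality for entropy, moving the cut from $\lfloor ny\rfloor$ to $a_n$ changes the entropy by at most that of the block between the two cuts. By Lemma \ref{lem:block} and \eqref{philocal}, this is at most $C\theta n+o(n)$ for every $\theta>0$, with $C$ independent of $\theta$. Hence it is $o(n)$, uniformly in time. Proposition \ref{prop:flux} now bounds the upper limit in the theorem by $C(1+T)M^{-1/5}$, with $C$ independent of $M$. Let $M\to\infty$.
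\end{proof}

\section{Local Second Law}\label{sec:second}

In this section $\rho^n$ is in local equilibrium with an admissible profile, and $\kappa(y)$ is the associated function. The energy $\av{H_n}$ is conserved, and it is $O(n)$ by \eqref{le2}. Since $\kappa$ is continuous, we can choose $\theta(y)$ in a fixed compact subset of $(0,\infty)$ so that $\cS(\kappa(y))=\varphi(\theta(y))+\theta(y)\kappa(y)$.

\subsection{Entropy of a macroscopic interval}

\begin{lemma}\label{lem:second}
For $0\le y<y'\le1$, uniformly in $t\in[0,T]$,
\[
S\big(\rho^n(nt)_{(ny,ny']}\big)\ge n\int_y^{y'}\cS(\kappa)-o(n).
\]
\end{lemma}

\begin{proof}
Start at time zero. Since $r_x,e_x\ge0$ and $|\av{p_x}|\le m_x/2+\av{e_x}$, the limit \eqref{le2} extends to indicators of intervals. For the block corresponding to an interval $I$ we thus have
\[
\frac{\cA(\rho^n)}n\to\Big(\int_I\me-\frac{\bar m}{2|I|}\Big(\int_I\mv\Big)^2\Big)^{1/3}\Big(\int_I\mr\Big)^{2/3}.
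\]
As $|I|\to0$ this is $|I|(\kappa(y_I)+o(1))$, uniformly in $y_I\in I$. Divide $(y,y']$ into short intervals, and use subadditivity, Lemma \ref{lem:block} with $\theta=\theta(y_I)$, and \eqref{philocal}. This gives $S(\rho^n_{(ny,ny']})\le n\int_y^{y'}\cS(\kappa)+o(n)$ for all $y<y'$. Apply this bound to $(0,y]$ and to $(y,1]$. By \eqref{le3} and subadditivity,
\[
S(\rho^n_{(0,ny]})=n\int_0^y\cS(\kappa)+o(n).
\]
By Theorem \ref{thm:entropy}, the same holds at time $nt$. It remains to use $S(\sigma_{(ny,ny']})\ge S(\sigma_{(0,ny']})-S(\sigma_{(0,ny]})$.
\end{proof}

\subsection{A lower bound on the energy}

We do not yet know that the positions are concentrated at positive times. We therefore need test functions that depend on both the label $y\in[0,1]$ and the position $Q\in\R_+$. For such a function, write $\gamma_x=\gamma(x/n,Q_x)$. With averages taken in $\rho^n(nt)$, define
\begin{gather*}
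\cK[\gamma;v]=\frac1n\sum_{x=1}^n\Big\langle\frac{(p_x-m_xv_x)\gamma_x(p_x-m_xv_x)}{2m_x}+\gamma_x\frac g{r_x^2}\Big\rangle,\\
\cR[\varpi]=\sum_{x=1}^n\Big\langle\int_{Q_{x-1}}^{Q_x}\varpi\big(\tfrac xn,Q\big)\,dQ\Big\rangle,\qquad\cM[\gamma]=\frac1n\sum_{x=1}^nm_x\av{\gamma_x}.
\end{gather*}

\begin{proposition}\label{prop:clausius}
For every $C_0$ there are a constant $C$ and a sequence $\epsilon_n\to0$ with the following property. Let $\gamma(y,Q)$, $\varpi(y,Q)$, $v(y,Q)$ and $\Lambda_0(y)$ be $C_0$-Lipschitz, with $|v|\le C_0$ and $\gamma,\varpi,\Lambda_0\in[1/C_0,C_0]$. Then, for all $t\in[0,T]$,
\begin{equation}\label{clausius}
\cK[\gamma;v]+\cR[\varpi]\ge\int_0^1\Lambda_0\kappa\,dy-C\cM\big[(\Lambda_0-\Lambda(\gamma,\varpi))_+\big]-\epsilon_n .
\end{equation}
\end{proposition}

\begin{proof}
Fix a small $\epsilon>0$. Then fix an integer $J\ge\epsilon^{-2}$ such that $\kappa$ and $\cS(\kappa)$ oscillate by at most $\epsilon$ on intervals of length $1/J$. In what follows, $c$ and $C$ do not depend on $\epsilon$ or $J$. The terms $o(n)$ may depend on them, but are uniform in $t$ and in the test functions.

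\medskip\noindent\textit{Step 1. Conditioning.}
The $j$th block is $(a,b]$, with $a=\lfloor(j-1)n/J\rfloor$ and $b=\lfloor jn/J\rfloor$. Let $\av{L_j}$ be the part of $n(\cK+\cR)$ with $a<x\le b$, without the kinetic term of the particle $b$. The omitted terms are nonnegative.

Take a finite quadratic partition of unity in $Q_a$, with one member supported in $[1/\epsilon,\infty)$ and the others in intervals of length $\epsilon$. Take another in $Q_b-Q_a$, with two members supported in $[0,2\epsilon]$ and $[\epsilon,\infty)$. Apply \eqref{cond} to their product and to $\sigma=\rho^n(nt)$, and write $\cA_\alpha=\cA(\sigma^\alpha)$. Since $L_j$ contains neither $p_a$ nor $p_b$, we have $\av{L_j}_\sigma=\sum_\alpha w_\alpha\av{L_j}_{\sigma^\alpha}$.

Call $\alpha$ exceptional if one of its two factors has unbounded support, and regular otherwise. Let $w^*_j$ be the total weight of the exceptional $\alpha$. By Markov's inequality,
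\begin{equation}\label{exceptional}
\frac1J\sum_jw^*_j\le\av{Q_n}\Big(\epsilon+\frac1{\epsilon J}\Big)\le C\epsilon .
\end{equation}

\medskip\noindent\textit{Step 2. Freezing the coefficients.}
Let $\alpha$ be regular. On the support of $\zeta_\alpha$, all the points $(x/n,Q)$ that occur in $L_j$ lie within $C\epsilon$ of a single point. Denote by $\Lambda_\alpha$ and $v_\alpha$ the values of $\Lambda(\gamma,\varpi)$ and $v$ at that point. For a vector $\psi$ supported there,
\[
\|(p_x-m_xv_x)\psi\|^2\ge(1-\epsilon)\|(p_x-m_xv_\alpha)\psi\|^2-C\epsilon m_x^2\|\psi\|^2 .
\]
For large $n$ the mass of the block is at most $2\bar mn/J$. So \eqref{amgm} gives
\[
\av{L_j}_{\sigma^\alpha}\ge(1-C\epsilon)\Lambda_\alpha\cA_\alpha-C\epsilon n/J .
\]
For exceptional $\alpha$, the bounds on $\gamma,\varpi,v$ alone give $\av{L_j}_{\sigma^\alpha}\ge c\cA_\alpha-Cn/J$.

For regular $\alpha$ set $\lambda_\alpha=\min\{1,(1-C\epsilon)\Lambda_\alpha/\Lambda_0(j/J)\}$. For exceptional $\alpha$ let $\lambda_\alpha$ be a small constant. Then $\lambda_\alpha\in[c,1]$, and
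\begin{equation}\label{frozen}
\av{L_j}_\sigma\ge\Lambda_0(j/J)\sum_\alpha w_\alpha\lambda_\alpha\cA_\alpha-C\frac nJ(\epsilon+w_j^*).
\end{equation}
Moreover, for every $x\in(a,b]$,
\begin{equation}\label{lambda}
\sum_\alpha w_\alpha(1-\lambda_\alpha)\le C\big\langle(\Lambda_0-\Lambda(\gamma,\varpi))_+(x/n,Q_x)\big\rangle_\sigma+C\epsilon+w_j^* .
\end{equation}

\medskip\noindent\textit{Step 3. The entropy bound.}
Let $\kappa_j=\kappa(j/J)$ and $\theta_j=\theta(j/J)$. Apply Lemma \ref{lem:block} to $\sigma^\alpha$ with $\theta=\lambda_\alpha\theta_j$. Together with Lemma \ref{lem:second}, \eqref{cond} and \eqref{philocal}, this gives
\[
\frac nJ\big(\varphi(\theta_j)+\theta_j\kappa_j-\epsilon\big)\le\sum_\alpha w_\alpha\Big(\frac nJ\varphi(\lambda_\alpha\theta_j)+\lambda_\alpha\theta_j\cA_\alpha\Big)+o(n).
\]
Since $\varphi$ is locally Lipschitz,
\[
\sum_\alpha w_\alpha\lambda_\alpha\cA_\alpha\ge\frac nJ\Big(\kappa_j-C\epsilon-C\sum_\alpha w_\alpha(1-\lambda_\alpha)\Big)-o(n).
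\]
Insert this in \eqref{frozen}, and use \eqref{lambda} averaged over $x$, recalling that $m_x\ge m_{\min}$. Sum over $j$ and use \eqref{exceptional}. We obtain \eqref{clausius} with the error $C\epsilon+o(1)$, and $\epsilon$ is arbitrary.
\end{proof}

\section{Energy Evolution}\label{sec:energy}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Averages are taken in $\rho^n(nt)$, and a dot is a derivative in the macroscopic time $t$. All terms $o(1)$ are uniform in $t\in[0,T]$.

\medskip\noindent\textit{Step 1. The modulated energy.}
The function $\mq(t,y)=\int_0^y\mr$ satisfies $\partial_t\mq=\mv$. Define the velocity in physical space by $w(t,\mq(t,y))=\mv(t,y)$, and extend it to a compactly supported $C^3$ function on $[0,T]\times\R$. Then $w(t,0)=0$. Put $\ma=\partial_t\mr/\mr$, so that $\partial_t\mP=-3\ma\mP$. Let $\omega(z)=z^2/(1+z^2)$, and define the following functions of $(t,y,Q)$:
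\[
\delta_1=\partial_Qw-\ma,\qquad\delta_2=\partial_tw+w\partial_Qw-\partial_t\mv,\qquad\delta_3=\omega'(Q-\mq),\qquad d=\omega(Q-\mq).
\]
The $\delta_i$ are bounded and Lipschitz, and they vanish at $Q=\mq(t,y)$. Hence
\begin{equation}\label{delta}
\delta_1^2+\delta_2^2+\delta_3^2\le Cd .
\end{equation}

We discretize the pressure in the mass coordinate: $P_x(t)=\mP(t,M_{x-1}/M_n)$ for $1\le x\le n+1$. By the law of large numbers, $\max_x|M_x/M_n-x/n|\to0$. Therefore, uniformly in $x$,
\begin{equation}\label{Px}
P_{n+1}=P_*,\qquad P_{x+1}-P_x=-\frac{m_x}n\big(\partial_t\mv(t,\tfrac xn)+o(1)\big),
\end{equation}
and $P_x$, $\dot P_x$ differ by $o(1)$ from $\mP$, $\partial_t\mP$ at $(t,x/n)$. Define
\[
\cE_n=\cK[1;w]+\frac1n\sum_{x=1}^nP_x\av{r_x}-\frac32\int_0^1\mP\mr\,dy,\qquad\cD_n=\cM[d].
\]
We also need the relative momentum
\[
\cJ[F]=\frac1n\sum_{x=1}^n\re\big\langle F_x\,(p_x-m_xw(t,Q_x))\big\rangle .
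\]
For a function $f(y)$ we have the identities
\begin{equation}\label{fields}
\begin{aligned}
\frac1n\sum_xf(\tfrac xn)\av{p_x}&=\cJ[f]+\cM[fw],\\
\frac1n\sum_xf(\tfrac xn)\av{e_x}&=\cK[f;w]+\cJ[fw]+\cM[fw^2/2].
\end{aligned}
\end{equation}
If $\cD_n\to0$, then $\cM[F]\to\bar m\int F(y,\mq(t,y))\,dy$ for every bounded Lipschitz $F$.

At time zero, \eqref{le1} and the monotonicity of $Q_x$ in $x$ give $\cD_n(0)\to0$. By Cauchy--Schwarz, $|\cJ[w-\mv]|\le C\cD_n^{1/2}$. Hence \eqref{le2} and \eqref{fields} give $\cJ[w]\to0$ and $\cK[1;w]\to\frac12\int\mP\mr$. It follows that $\cE_n(0)\to0$.

At every time, $\Lambda(1,\mP)\kappa=\frac32\mP\mr$. So Proposition \ref{prop:clausius}, with $\gamma=1$, $\varpi=\mP$, $v=w$ and $\Lambda_0=\Lambda(1,\mP)$, gives
\begin{equation}\label{positive}
\cE_n\ge-o(1).
\end{equation}

\medskip\noindent\textit{Step 2. Time derivatives.}
For a $C^1$ function $F(t,Q)$ with bounded derivatives,
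\begin{equation}\label{transport}
\frac d{dt}\av{F(t,Q_x)}=\av{\partial_tF+w\partial_QF}+\frac1{m_x}\re\av{\partial_QF\,(p_x-m_xw)} .
\end{equation}
Since $|\omega'(Q-\mq)(w-\mv)|\le Cd$, this gives
\begin{equation}\label{Ddot}
\dot\cD_n\le C\cD_n+\cJ[\delta_3].
\end{equation}

Let $X_x=w(t,Q_x)$. Expanding the square and summing by parts, we have
\[
\cE_n=\frac{\av{H_n}}n-\frac{\av{G_X}}n+\cM[w^2/2]-\sum_{x=1}^n(P_{x+1}-P_x)\av{Q_x}-\frac32\int_0^1\mP\mr\,dy .
\]
The first term is constant. For the second we use Lemma \ref{lem:virial}(ii), which applies because $w(t,0)=0$. We have $Xr_x=\frac{r_x}n\partial_Qw(t,Q_x)+O(r_x^2/n^2)$ and $\sum_x\av{g/r_x}\le Cn$. Therefore
\[
\Big\langle T_X+\sum_x\frac{2g}{r_x^3}Xr_x\Big\rangle=2\cK[\partial_Qw;0]+O(1/n).
\]
This is where scale invariance closes the momentum equation. Now
\[
2\cK[\partial_Qw;0]=2\cK[\partial_Qw;w]+2\cJ[w\partial_Qw]+\cM[w^2\partial_Qw],
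\]
and the explicit time dependence of $G_X/n$ contributes $\cJ[\partial_tw]+\cM[w\partial_tw]$. Using \eqref{transport} for $\cM[w^2/2]$, we get
\[
\frac d{dt}\Big(\cM[w^2/2]-\frac{\av{G_X}}n\Big)=-2\cK[\partial_Qw;w]-\cJ[\partial_tw+w\partial_Qw]+P_*\av{w(t,Q_n)}+o(1).
\]
Next, \eqref{transport}, \eqref{Px} and a summation by parts give
\[
-\frac d{dt}\sum_x(P_{x+1}-P_x)\av{Q_x}=\cR[\partial_t\mP+\mP\partial_Qw]+\cJ[\partial_t\mv]-P_*\av{w(t,Q_n)}+o(1).
\]
The errors are controlled by $\av{Q_n}\le C$ and $\frac1n\sum_x|\av{p_x-m_xw}|\le C$. Finally, $\partial_t(\mP\mr)=-2\ma\mP\mr$. Altogether,
\begin{equation}\label{Edot}
\dot\cE_n=-\cK[2\ma+2\delta_1;w]-\cR[\mP(2\ma-\delta_1)]-\cJ[\delta_2]+3\int_0^1\ma\mP\mr\,dy+o(1).
\end{equation}

\medskip\noindent\textit{Step 3. Gronwall's inequality.}
Choose a constant $C_1$ such that $k:=C_1+2\ma\ge1+4\|\delta_1\|_\infty$, and set
\[
\gamma=k+2\delta_1,\qquad\varpi=\mP(k-\delta_1),\qquad v=w-\frac{\delta_2-\delta_3}\gamma,\qquad\Lambda_0=k\Lambda(1,\mP).
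\]
Completing the square gives
\[
\cK[\gamma;w]+\cJ[\delta_2-\delta_3]=\cK[\gamma;v]-\cM[(\delta_2-\delta_3)^2/2\gamma].
\]
By \eqref{Edot} and \eqref{delta}, we thus have
\[
C_1\cE_n-\dot\cE_n-\cJ[\delta_3]\ge\cK[\gamma;v]+\cR[\varpi]-\int_0^1\Lambda_0\kappa\,dy-C\cD_n-o(1).
\]
The terms of first order in $\delta_1$ cancel in $\Lambda(\gamma,\varpi)$:
\[
\frac{\Lambda(\gamma,\varpi)}{\Lambda_0}=\Big(1+\frac{2\delta_1}k\Big)^{1/3}\Big(1-\frac{\delta_1}k\Big)^{2/3}\ge1-C\delta_1^2\ge1-Cd .
\]
Proposition \ref{prop:clausius} therefore gives $C_1\cE_n-\dot\cE_n-\cJ[\delta_3]\ge-C\cD_n-o(1)$. With \eqref{Ddot} and \eqref{positive},
\[
\frac d{dt}(\cE_n+\cD_n)\le C(\cE_n+\cD_n)+o(1).
\]
By Step 1 and Gronwall's lemma, $\cE_n\to0$ and $\cD_n\to0$, uniformly on $[0,T]$.

\medskip\noindent\textit{Step 4. Convergence of the fields.}
Let $f_1(y)$, $f_2(y)$ and $F(y,Q)$ be bounded and Lipschitz, and let $\epsilon$ be small, of either sign. Apply Proposition \ref{prop:clausius} with $\gamma=1+\epsilon f_1$, $\varpi=\mP+\epsilon f_2$, $v=w-\epsilon F$ and $\Lambda_0=\Lambda(\gamma,\varpi)$. Since $\cE_n\to0$,
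\[
\epsilon\big(\cK[f_1;w]+\cR[f_2]+\cJ[F]\big)\ge\epsilon\int_0^1\big(\tfrac12f_1\mP\mr+f_2\mr\big)dy-C\epsilon^2-o(1).
\]
Let $n\to\infty$ and then $\epsilon\to0^\pm$. We obtain
\[
\cK[f_1;w]\to\frac12\int f_1\mP\mr,\qquad\cR[f_2]\to\int f_2\mr,\qquad\cJ[F]\to0 .
\]
By \eqref{fields} this proves \eqref{le2} at time $t$ for Lipschitz $f$. The energy bound extends it to continuous $f$.

In particular $\av{Q_{\lfloor ny\rfloor}}\to\mq(t,y)$. Since $\cD_n\to0$ and $Q_x\le Q_{\lfloor ny\rfloor}$ for $x\le ny$, we also have $\av{(\mq(t,y)-Q_{\lfloor ny\rfloor})_+}\to0$. These two limits give \eqref{le1}. Condition \eqref{le3} holds because neither $S(\rho^n(nt))$ nor $\kappa$ depends on $t$.

Finally, let $\rho^n=\rho^n_{\beta,u,P}$. The function $\theta=3\beta(t)(\mP(t)/2)^{2/3}$ does not depend on $t$. The relative entropy in the theorem equals $-S(\rho^n)+\av{H^n_{\beta(t),\mv(t),\mP(t)}}+\log Z_n$, with $Z_n$ taken at the parameters of time $t$. By \eqref{le2}, \eqref{le3} and Proposition \ref{prop:gibbs}, this is $n\int(-\cS(\kappa)+\theta\kappa+\varphi(\theta))\,dy+o(n)=o(n)$.
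\end{proof}

\appendix
\section{The Limiting Function and Locally Gibbs States}\label{app}

We prove that $\varphi$ is $C^1$, and we prove Proposition \ref{prop:gibbs}. Only Section \ref{sec:pb} is used. Write $H^n_\beta=H^n_{\beta,u,P}$, and note that $\theta=\Lambda(\beta,\beta P)$.

\medskip\noindent\textit{Step 1. The free energy.}
Let $\av{H_n}_{\sigma^n}=O(n)$. Divide the chain into $J$ macroscopic blocks. In each block use Lemma \ref{lem:block}, \eqref{philocal} and \eqref{amgm}, with the coefficients frozen. By subadditivity, and letting $J\to\infty$ after $n\to\infty$,
\begin{equation}\label{variational}
S(\sigma^n)-\av{H^n_\beta}_{\sigma^n}\le n\int_0^1\varphi(\theta)\,dy+o(n).
\end{equation}

For a lower bound, fix $N$ and $\epsilon>0$. Divide the particles into consecutive groups $B_j$ of size $N$, the last one possibly smaller. Let $\beta_j,P_j,\theta_j$ be the parameters at a site of $B_j$. Let $k_j$ attain the maximum that defines $\varphi_{B_j}((1+\epsilon)\theta_j)$, and put $A_j=A_{B_j}(k_j)$. Place the groups in adjacent boxes of lengths $\ell_j=A_j(2/P_j)^{1/3}$. In each box take the uniform mixture of the first $k_j$ eigenfunctions, and multiply all wave functions by $\exp(i\sum_xm_xu_xq_x)$. This state has entropy $\sum_j\log k_j$, and for large $n$
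\[
\av{H^n_\beta}\le(1+\epsilon)\sum_j\beta_j\big(A_j^3/\ell_j^2+P_j\ell_j\big)=(1+\epsilon)\sum_j\theta_jA_j .
\]
The Gibbs variational principle gives $\log Z_n\ge\sum_j\varphi_{B_j}((1+\epsilon)\theta_j)$. Apply the law of large numbers, and then let $N\to\infty$ and $\epsilon\to0$. We get $\log Z_n\ge n\int\varphi(\theta)-o(n)$. The exceptional null set does not depend on the profiles: by monotonicity in $\theta$, it is enough to consider rational step functions.

The Golden--Thompson inequality gives $Z_n\le\prod_x(m_x/2\pi\beta_x)^{1/2}(\beta_xP_x)^{-1}\le e^{Cn}$, and likewise with $\beta/2$ in place of $\beta$. By convexity, the locally Gibbs state satisfies $\av{H^n_\beta}\le2\log(Z_n(\beta/2)/Z_n(\beta))\le Cn$. So \eqref{variational} applies to it, and
\begin{equation}\label{freeenergy}
\frac1n\log Z_n\to\int_0^1\varphi(\theta)\,dy .
\end{equation}

\medskip\noindent\textit{Step 2. Differentiability.}
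Take $\beta=1$, $u=0$ and $P$ constant. We show that $0\le\partial_P^2\log Z_n\le Cn$, locally uniformly in $P$. By \eqref{freeenergy}, this implies $\varphi\in C^1$.

Let $V(r)=g/r^2$ for $r>0$ and $V=+\infty$ otherwise; this function is convex. In the Feynman--Kac formula for $Z_n$, write each loop as its time average $q_x$ plus a centered Brownian bridge $b_x$, with variance parameter $1/m_x$. Put $\xi_x=b_x-b_{x-1}$, with $b_0=0$. Up to a factor independent of $P$,
\[
Z_n=\mathbf{E}\prod_{x=1}^n\int_\R\exp\Big(-Pr_x-\int_0^1V(r_x+\xi_x(\tau))\,d\tau\Big)dr_x,
\]
where $\mathbf{E}$ is the Gaussian expectation over the bridges. Hence $\partial_P^2\log Z_n$ is the variance of $\sum_xr_x$ under the corresponding probability measure on $(r,b)$.

Given $b$, the $r_x$ are independent, with laws $\nu_{\xi_x}$ proportional to the integrands above. If $\xi\le\xi'$ pointwise, convexity of $V$ makes the ratio of the densities of $\nu_\xi$ and $\nu_{\xi'}$ nondecreasing. So $\nu_\xi$ stochastically dominates $\nu_{\xi'}$. Also, adding a constant $h$ to $\xi$ translates $\nu_\xi$ by $-h$. This has two consequences. First, $r_x+\min\xi_x$ is positive and stochastically dominated by $\nu_0$, so the conditional variance of $\sum_xr_x$ is at most $Cn$. Second, the mean of $\nu_\xi$ is $1$-Lipschitz in $\xi$ for the supremum norm. Since $m_x\ge m_{\min}$, the conditional mean of $\sum_xr_x$ is then $C\sqrt n$-Lipschitz in $b$ for the Cameron--Martin norm.

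By Pr\'ekopa's theorem, the marginal law of $b$ has a log-concave density with respect to the Gaussian law. Under such a measure, the variance of a function is at most the square of its Cameron--Martin Lipschitz constant (Brascamp and Lieb \cite{BL}; see \cite{FU} for Wiener space). So the conditional mean has variance at most $Cn$, and the claim follows.

\medskip\noindent\textit{Step 3. The profile.}
Call a sequence $\sigma^n$ optimal if $\av{H_n}=O(n)$ and equality holds in \eqref{variational}. The locally Gibbs states are optimal. Apply \eqref{variational} to an optimal sequence with other parameters $(\tilde\beta,\tilde u,\tilde P)$:
\[
\big\langle H^n_{\tilde\beta,\tilde u,\tilde P}-H^n_{\beta,u,P}\big\rangle_{\sigma^n}\ge n\int_0^1\big(\varphi(\theta)-\varphi(\tilde\theta)\big)dy-o(n).
\]
Perturb each of the three functions $\beta$, $\beta P$ and $u$ by $\pm\epsilon f$, keeping the other two fixed, and let $\epsilon\to0$. With $\kappa=-\varphi'(\theta)$, we find the following limiting densities: the energy relative to $u$ is $\kappa\theta/3\beta=P\mr/2$, the elongation is $2\kappa\theta/(3\beta P)=\mr$, and the momentum is $\bar mu$. This is \eqref{le2}. Optimality then gives \eqref{le3}.

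In particular $\av{Q_{\lfloor ny\rfloor}}\to\mq(y)$ along every optimal sequence or subsequence. To prove \eqref{le1}, it remains to show that the locally Gibbs state gives a vanishing probability to the event $\{Q_{\lfloor ny\rfloor}\le\mq(y)-2\delta\}$, for each $\delta>0$. Suppose that this probability stays bounded below along a subsequence. Use a partition $\zeta_1^2+\zeta_2^2=1$ in the variable $Q_{\lfloor ny\rfloor}$, with $\zeta_1=1$ below $\mq(y)-2\delta$ and $\zeta_1=0$ above $\mq(y)-\delta$. By \eqref{cond},
\[
\sum_\alpha w_\alpha\big(S(\sigma^\alpha)-\av{H^n_\beta}_{\sigma^\alpha}\big)\ge\log Z_n-C .
\]
Each bracket is at most $\log Z_n$, and $w_1$ is bounded below. So $\sigma^1$ is optimal. But in $\sigma^1$ the mean of $Q_{\lfloor ny\rfloor}$ is at most $\mq(y)-\delta$, which is a contradiction.

\medskip\noindent\textit{Step 4. Arbitrary admissible profiles.}
Given such a profile and an integer $J$, choose $\theta_J(j/J)$ with $-\varphi'(\theta_J(j/J))=\kappa(j/J)$, and interpolate linearly. Since $\varphi'$ is monotone, $-\varphi'(\theta_J)\to\kappa$ uniformly. Take the locally Gibbs states with $u=\mv$, $P=\mP$ and $\beta=\theta_J/\Lambda(1,\mP)$, and let $J$ tend to infinity slowly enough with $n$. They are in local equilibrium with the given profile. This completes the proof of Proposition \ref{prop:gibbs}.\qed

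\begin{thebibliography}{99}\small

\bibitem{BHO} C.~Bernardin, F.~Huveneers, S.~Olla, \emph{Hydrodynamic limit for a disordered harmonic chain}, Comm. Math. Phys. \textbf{365} (2019); arXiv:1710.08848.

\bibitem{BDS} C.~Boldrighini, R.~L.~Dobrushin, Yu.~M.~Sukhov, \emph{One-dimensional hard rod caricature of hydrodynamics}, J. Stat. Phys. \textbf{31} (1983).

\bibitem{BL} H.~J.~Brascamp, E.~H.~Lieb, \emph{On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation}, J. Funct. Anal. \textbf{22} (1976).

\bibitem{EO} N.~Braxmeier-Even, S.~Olla, \emph{Hydrodynamic limit for a Hamiltonian system with boundary conditions and conservative noise}, Arch. Ration. Mech. Anal. \textbf{213} (2014); arXiv:1009.2175.

\bibitem{BF} J.~B\v{r}ezina, E.~Feireisl, \emph{Measure-valued solutions to the complete Euler system}, J. Math. Soc. Japan \textbf{70} (2018).

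\bibitem{CSWZ} X.~Chen, S.~Shen, J.~Wu, Z.~Zhang, \emph{The derivation of the compressible Euler equation from quantum many-body dynamics}, arXiv:2112.14897.

\bibitem{CLS} N.~Chernov, J.~L.~Lebowitz, Ya.~Sinai, \emph{Scaling dynamics of a massive piston in a cube filled with ideal gas: exact results}, arXiv:cond-mat/0212637.

\bibitem{CLV} A.~M.~Childs, D.~W.~Leung, G.~Vidal, \emph{Reversible simulation of bipartite product Hamiltonians}, IEEE Trans. Inform. Theory \textbf{50} (2004).

\bibitem{CSZ} J.~Chong, S.~Shen, Z.~Zhang, \emph{Derivation of the compressible Euler equations from the dynamics of interacting Bose gas in the hard-core limit regime}, arXiv:2409.14812.

\bibitem{Da} C.~M.~Dafermos, \emph{The second law of thermodynamics and stability}, Arch. Ration. Mech. Anal. \textbf{70} (1979).

\bibitem{DHM} Y.~Deng, Z.~Hani, X.~Ma, \emph{Hilbert's sixth problem: derivation of fluid equations via Boltzmann's kinetic theory}, arXiv:2503.01800.

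\bibitem{DHO} W.~De~Roeck, F.~Huveneers, S.~Olla, \emph{Subdiffusion in one-dimensional Hamiltonian chains with sparse interactions}, J. Stat. Phys. \textbf{180} (2020).

\bibitem{Do} B.~Doyon, \emph{Hydrodynamic projections and the emergence of linearised Euler equations in one-dimensional isolated systems}, Comm. Math. Phys. \textbf{391} (2022).

\bibitem{DMNS} C.~Dwork, F.~McSherry, K.~Nissim, A.~Smith, \emph{Calibrating noise to sensitivity in private data analysis}, Theory of Cryptography Conference, 2006.

\bibitem{FU} D.~Feyel, A.~S.~\"Ust\"unel, \emph{The notion of convexity and concavity on Wiener space}, J. Funct. Anal. \textbf{176} (2000).

\bibitem{Ha} A.~Hannani, \emph{Hydrodynamic limit for a disordered quantum harmonic chain}, arXiv preprint (2020); Comm. Math. Phys. (2022).

\bibitem{HH} A.~Hannani, F.~Huveneers, \emph{Derivation of Euler equations from quantum and classical microscopic dynamics}, arXiv:2209.06645.

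\bibitem{Ki} J.~F.~C.~Kingman, \emph{Subadditive ergodic theory}, Ann. Probab. \textbf{1} (1973).

\bibitem{MS} C.~B.~Mendl, H.~Spohn, \emph{Equilibrium time-correlation functions for one-dimensional hard-point systems}, arXiv:1403.0213.

\bibitem{Mo} C.~B.~Morrey, \emph{On the derivation of the equations of hydrodynamics from statistical mechanics}, Comm. Pure Appl. Math. \textbf{8} (1955).

\bibitem{NY} B.~Nachtergaele, H.-T.~Yau, \emph{Derivation of the Euler equations from quantum dynamics}, Comm. Math. Phys. \textbf{243} (2003); arXiv:math-ph/0209027.

\bibitem{NRH} A.~Nahum, J.~Ruhman, D.~A.~Huse, \emph{Dynamics of entanglement and transport in one-dimensional systems with quenched randomness}, Phys. Rev. B \textbf{98} (2018).

\bibitem{OP} M.~Ohya, D.~Petz, \emph{Quantum Entropy and Its Use}, Springer, 1993.

\bibitem{OVY} S.~Olla, S.~R.~S.~Varadhan, H.-T.~Yau, \emph{Hydrodynamical limit for a Hamiltonian system with weak noise}, Comm. Math. Phys. \textbf{155} (1993).

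\bibitem{PS} M.~Pulvirenti, S.~Simonella, \emph{Some considerations on the fluid-dynamical limit of particle systems}, arXiv:2609.18550.

\bibitem{Sa} G.~Savar\'e, \emph{Regularity results for elliptic equations in Lipschitz domains}, J. Funct. Anal. \textbf{152} (1998).

\bibitem{VMV} K.~Van~Acoleyen, M.~Mari\"en, F.~Verstraete, \emph{Entanglement rates and area laws}, Phys. Rev. Lett. \textbf{111} (2013); arXiv:1304.5931.

\end{thebibliography}

\end{document}
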